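\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\numberwithin{equation}{section}

\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\theoremstyle{remark}
\newtheorem{case}{Case}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\B{\mathbb{B}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\fc{\mathfrak{c}}

\begin{document}

\begin{center}
\LARGE A counterexample to Shub's growth rate conjecture on the three-sphere
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
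\end{center}
\bigskip

\paragraph{Abstract.}
For every $d\geq 2$ we construct a $C^1$ map of the three-sphere of degree $d$ whose $n$-th iterate has $O(d^{n/2})$ fixed points. This disproves Shub's growth rate conjecture in dimension three. We then suspend the example and, using the recent proof of the conjecture on the two-sphere, determine exactly the spheres on which it holds.

\section{Introduction}

Let $M$ be a closed manifold and $f:M\to M$ a $C^1$ map. The fixed points of the iterate $f^n$ are the points where its graph meets the diagonal. Counted with multiplicity, they give the Lefschetz number $\Lef(f^n)$. Shub conjectured that the count without multiplicity grows at least as fast. In this paper we construct, for every $d\geq2$, a $C^1$ map $f:S^3\to S^3$ of degree $d$ with
\begin{equation*}
\#\Fix(f^n)\leq C\,d^{n/2}\quad\text{for all } n\geq1
\end{equation*}
(Theorem \ref{main}), which answers the conjecture in the negative. It follows that the conjecture holds on $S^m$ if and only if $m\leq 2$ (Corollary \ref{sharp}).

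The conjecture asserts that every $C^1$ map has the following property.

\begin{defn}
The map $f$ satisfies the \emph{growth rate inequality} if
\begin{equation*}
\limsup_{n\to\infty}\frac1n\log\#\Fix(f^n)\geq\limsup_{n\to\infty}\frac1n\log|\Lef(f^n)|.
\end{equation*}
\end{defn}

\begin{rem}
For a map of $S^m$ of degree $d$ we have $\Lef(f^n)=1+(-1)^md^n$. So the right-hand side is $\log|d|$ when $|d|\geq2$.
\end{rem}

The inequality fails for continuous maps. Shub and Sullivan \cite{SS} proved that, for a $C^1$ map, the indices of a fixed point that is isolated for all iterates form a bounded sequence. They deduced that unbounded Lefschetz numbers force infinitely many periodic points, and they asked about the growth rate; see also \cite[Problem 4]{Shub74} and \cite{Shub78}. On surfaces the inequality was proved for maps preserving a singular foliation \cite{PS,HMS}, and Myszkowski \cite[Theorem A]{My} has now proved it for all $C^1$ maps of $S^2$. On $S^m$ with $m\geq3$ there are positive results for maps that preserve a foliation or a sphere of codimension two \cite{BH,GMN16,GMN18}. We refer to \cite{Xavier} for a survey. The related entropy conjecture has been disproved for $C^1$ maps \cite{OAI}, but that conjecture is true on spheres \cite{MP}. In particular our examples have topological entropy at least $\log d$.

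In Section \ref{cylinder} we construct a $C^1$ covering map $F$ of degree $d$ of a cylinder. Apart from $O(d^{n/2})$ exceptions, the fixed points of $F^n$ are attracting, and every long attracting cycle passes through a point where $DF$ is small. In Section \ref{sphere} we add a strongly expanding third coordinate. We join exponentially many cycles of the same period by a tree of periodic points, and we replace each tree by a single periodic point.

For one period at a time, merging periodic points in dimension at least three is well understood; see Graff and Jezierski \cite{GJ}. The difficulty here is to treat all periods with one $C^1$ map and to create no other cycles. Several of our tools are adapted from elsewhere. Lemma \ref{marker} is a one-sided form of Krieger's marker lemma \cite{Kr}, proved by selecting local minima as in \cite{CV}. Lemma \ref{power} is a weak form of the theorem on local periodicity of Mignosi, Restivo, and Salemi \cite{MRS}. The circle map is built by prescribing gap lengths, as in Denjoy's example \cite{De}, and is extended to the cylinder by averaging, as in \cite{BA}. Changing a return map by a small perturbation along a long cycle is in the spirit of Franks' lemma \cite{Fr}, and the last step resembles Takens' merging of critical points \cite{Ta}. We prove the versions that we use.

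In Section \ref{consequences} we pass to higher dimensions and record a consequence for fixed point indices. We make no claim about maps smoother than $C^1$, or about negative degrees on $S^3$.

\section{A covering map of the cylinder}\label{cylinder}

Fix $d\geq2$ and put $E=10^4$, $K=10^9$, and $L=2K$. Four more parameters $\lambda$, $n_0$, $A$, $\Lambda$ will be chosen in this order, each sufficiently large in terms of the earlier ones. In this section $C$ denotes constants that depend only on $d$. The construction has four steps.
\begin{enumerate}
\item Mark one point on each cycle of the shift, so that marked points recur slowly (Lemma \ref{marker}).
\item Realize the shift by a map $F$ of a cylinder, with small derivative at the marked points (Proposition \ref{propF}), and estimate its inverse branches (Lemma \ref{branch}).
\item Extend to a map of $S^3$ with trees of periodic points (Proposition \ref{propf1}).
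\item Collapse the trees and count (Theorem \ref{main}).
\end{enumerate}

\subsection{Marked words}

\emph{Words} are finite and \emph{sequences} are infinite, both with letters $\alpha\in\{0,\ldots,d-1\}$. We write $|w|$ for the length of $w$, and $\sigma$ for the map that deletes the first letter. A word is \emph{primitive} if it is not a power of a shorter word. We use the theorem of Fine and Wilf \cite{FW}: a word with periods $q$ and $q'$ and length at least $q+q'$ has period $\gcd(q,q')$.

\begin{lem}\label{marker}
We can choose one sequence $W^\infty$, with $W$ primitive, from each periodic orbit of $\sigma$ so that the following hold. We call $W$ and $W^\infty$ \emph{marked}.
\begin{enumerate}
\item\label{m1} If $W$ and $U$ are marked, $j\geq1$, and $\sigma^jW^\infty$ and $U^\infty$ agree in their first $12j$ letters, then $\min(|W|,|U|)<2j$.
\item\label{m2} If a sequence of period $n$ agrees with a marked sequence in its first $13n$ letters, then the two are equal.
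\end{enumerate}
\end{lem}

\begin{proof}
We construct sets of sequences $\cM_0\supset\cM_1\supset\cdots$ with three properties.
\begin{itemize}
\item Membership in $\cM_k$ depends only on the first $6\cdot2^k$ letters.
\item If $\xi$ and $\sigma^j\xi$ are in $\cM_k$ and $j\geq1$, then $j\geq2^k$.
\item $\cM_k$ meets every periodic orbit of least period at least $2^k$.
\end{itemize}
Let $\cM_0$ consist of all sequences, and fix a total order on words. Call $\xi\in\cM_k$ \emph{short} if it returns to $\cM_k$ at some time $t<2^{k+1}$. For the least such $t\geq1$, put $\xi^+=\sigma^t\xi$ and let $v(\xi)$ be the first $t$ letters of $\xi$. Let $\cM_{k+1}$ consist of the $\xi\in\cM_k$ that are not short, together with those for which $\xi,\xi^+,\xi^{++}$ are all short and
\begin{equation*}
v(\xi)>v(\xi^+)\leq v(\xi^{++}).
\end{equation*}
This rule depends only on the visits to $\cM_k$ before time $6\cdot2^k$ and on the letters up to that time, which gives the first property. If $\xi\in\cM_{k+1}$ is short, then $\xi^+\notin\cM_{k+1}$, which gives the second. For the third, take an orbit of least period at least $2^{k+1}$. We may assume that all its points in $\cM_k$ are short. Their words $v(\xi)$ form a periodic, nonconstant sequence, so the displayed pattern occurs.

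From an orbit of least period $n$, mark a point of $\cM_k$ with $k=\lfloor\log_2n\rfloor$. In (\ref{m1}), choose $k$ with $j<2^k\leq2j$. If both lengths were at least $2j$, then $W^\infty$ and $U^\infty$ would lie in $\cM_k$. So would $\sigma^jW^\infty$, which is impossible. In (\ref{m2}), let $U^\infty$ be the marked sequence. By (\ref{m1}) with $W=U$ and $j=n$ we have $|U|<2n$, and the Fine--Wilf theorem applies.
\end{proof}

\begin{lem}\label{power}
For each marked $W$ there is a prefix $v_W$ of $W^\infty$ with $13|W|\leq|v_W|<14|W|$ that does not end in an $L$-th power.
\end{lem}

\begin{proof}
Since $L>14$, it is enough to find a position in $\cdots WWW\cdots$ that is not the end of an $L$-th power of a word shorter than $W$. Suppose there is none. Let $q<|W|$ be least such that every position ends an $L$-th power of a word of length at most $q$. Some position $i$ ends an $L$-th power of a word of length $q$, but of no shorter word. Let $v$ be the longest factor of period $q$ ending at $i$. It is finite because $W$ is primitive.

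Take $i'\equiv i\pmod q$ such that the part of $v$ ending at $i'$ has length in $[2q,3q)$. An $L$-th power of a word of length $q'\leq q$ ends at $i'$. If $Lq'\leq2q$, this power lies in $v$, so a copy of it ends at $i$, contrary to the choice of $i$. Otherwise $v$ has period $\gcd(q,q')$ by Fine--Wilf, which forces $q'=q$. But then the power extends $v$ to the left, a contradiction.
\end{proof}

Going through the marked words in order of length, we declare $v_W$ to be a \emph{flip word} or not, so that
\begin{equation}\label{odd}
\#\{0\leq j<|W| : \sigma^jW^\infty\text{ begins with a flip word}\}\text{ is odd}.
\end{equation}
By Lemma \ref{marker}(\ref{m2}), the word $v_W$ occurs here only for $j=0$, later choices do not disturb (\ref{odd}), and no $v_W$ is a prefix of another.

Let $\cP$ be the set of nonempty prefixes of marked \emph{words}. For a word or sequence $w$, let $\kappa(w)-1$ be the supremum of the lengths of its prefixes in $\cP$. If $w$ is a nonempty word not in $\cP$, then all its extensions have the same $\kappa$. By Lemma \ref{marker}(\ref{m2}), a sequence of period $n$ has $\kappa\leq13n$. Define
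\begin{equation*}
r(\emptyset)=1,\qquad r(w)=\kappa(w)\,r(\sigma w)/\lambda.
\end{equation*}
Then $\lambda r(w\alpha)/r(w)$ is the product of $1+1/|v|$ over the suffixes $v\in\cP$ of $w\alpha$. By Lemma \ref{marker}(\ref{m1}), two such suffixes of lengths $k'<k$ satisfy $k'<12(k-k')$, that is, $k'<12k/13$. Hence, with $B=e^{13}$,
\begin{equation}\label{ratio}
\frac1\lambda\leq\frac{r(w\alpha)}{r(w)}\leq\frac B\lambda\leq\frac1{2d}.
\end{equation}

\subsection{A circle map}

Write an eventually periodic sequence as $\xi=wW^\infty$, with $W$ marked and $w$ as short as possible. Put $\hat\xi=wW^L$ and $\ell(\xi)=2^{-|W|}r(\hat\xi)$. For all other sequences put $\ell(\xi)=0$. For each word $v$, the sum of $\ell(\xi)$ over $\hat\xi=v$ is at most $r(v)$.

Define nested closed intervals $I_w$ of length
\begin{equation*}
|I_w|=(d+1)\sum_v r(v)+\sum_\xi\ell(\xi),
\end{equation*}
where $v$ and $\xi$ range over the words and sequences beginning with $w$. The interval $I_w$ consists of $d+1$ \emph{gaps of $w$}, each of length $r(w)$, alternating with the $d$ intervals $I_{w\alpha}$. These are placed in increasing order of $\alpha$ if $w$ contains an even number of occurrences of flip words, and in decreasing order otherwise. The intervals belonging to the prefixes of $\xi$ intersect in an interval $J_\xi$ of length $\ell(\xi)$. The gaps and the nondegenerate $J_\xi$ have full measure in $I_\emptyset$.

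If $v$ does not end in an $L$-th power, then $\hat\xi$ extends $v$ whenever $\xi$ does. So (\ref{ratio}) gives
\begin{equation}\label{round}
|I_v|\leq2(d+2)r(v)\quad\text{if $v=v_W$ or $|v|=1$.}
\end{equation}
Put $\ell_0=|I_\emptyset|+1$ and place $I_\emptyset=[\frac12,\ell_0-\frac12]$ in the circle $\R/\ell_0\Z$. Let $\vartheta$ reflect $I_v$ about its midpoint for each flip word $v$, and fix all other points. Write $I'_w=\vartheta(I_w)$ and $J'_\xi=\vartheta(J_\xi)$. For $w\neq\emptyset$, the intervals $I'_{w\alpha}$ lie in $I'_w$ in the same order as the $I_{(\sigma w)\alpha}$ lie in $I_{\sigma w}$.

\begin{lem}\label{lemG}
There is a $C^1$ covering map $G$ of the circle of degree $d$, with $0\leq G'\leq2\lambda$, that maps $I'_w$ onto $I_{\sigma w}$ for all $w\neq\emptyset$ and has the following properties.
\begin{enumerate}
\item\label{g1} $G'=\lambda/\kappa(w)$ within distance $r(w)/10$ of the endpoints of $I'_w$, for $w\neq\emptyset$. Also $G(x)=x/4$ for $|x|\leq1$.
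\item\label{g2} If $w$ is not a prefix of a marked sequence, then $G'\geq\lambda/\kappa(w)$ on $I'_w$. If $w$ is a prefix of a marked sequence $U^\infty$ and $|w|\geq13|U|$, then $G'\geq\lambda^{1-|U|}/(2\kappa(w))$ on $I'_w$.
\item\label{g3} $G'\leq2\lambda/|W|$ on $I_{v_W}$, and $\int (G')^{-K}\,dx\leq C$.
\item\label{g4} Let $\xi$ be periodic, and identify $J'_\xi$ and $J_{\sigma\xi}$ with $[-1,1]$ by increasing affine maps. If $\xi$ is not marked, then $G|_{J'_\xi}$ is the identity. If $\xi=W^\infty$ is marked, it is an odd diffeomorphism $g_W$ with $g_W(t)=t/2$ for $|t|\leq\frac12$ and $|g_W(t)|<|t|$ for $0<|t|<1$.
\end{enumerate}
\end{lem}

\begin{proof}
We prescribe a continuous $G'$ with the correct mean value on the $\vartheta$-image of each gap and on each nondegenerate $J'_\xi$.

The $d$ components of the complement of $\bigcup I_\alpha$ are mapped onto $(-\frac12,\frac12)$. Here we can arrange (\ref{g1}) with $\frac14\leq G'\leq2\lambda$. On a gap of $w\neq\emptyset$ the mean is $\lambda/\kappa(w)$, and the end values required by (\ref{g1}) lie between half the mean and the mean. We keep $G'$ between half and twice the mean, and constant if $w\notin\cP$.

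If $\xi$ is not marked, the mean on $J'_\xi$ is $\lambda/\kappa(\hat\xi)$. We use the end value $\lambda/\kappa(\xi)$, which may be $0$. If the two agree, we take $G'$ constant. Otherwise we keep $G'$ between the end value and twice the mean, and let it rise so quickly from the ends that
\begin{equation*}
\int_{J'_\xi}(G')^{-K}\,dx\leq\ell(\xi)\bigl(2\kappa(\hat\xi)/\lambda\bigr)^K.
\end{equation*}
If $\xi=W^\infty$ is marked and $|W|=n$, the mean is $\tau\lambda/\kappa(\xi)$, where $\tau=r(W^{L+1})/r(W^L)$ lies in $[\lambda^{-n},\frac14]$. We choose $g_W$ as in (\ref{g4}), convex on $[0,1]$, with $g_W'(1)=1/\tau$. The end value is again $\lambda/\kappa(\xi)$.

It remains to check continuity at an endpoint of a possibly degenerate $J'_\xi$, where we put $G'=\lambda/\kappa(\xi)$. Let $w$ be a long prefix of $\xi$. For the nondegenerate $J'_\eta\subset I'_w$ with $\eta\neq\xi$, the words $\hat\eta$ are then as long as we like. If $\kappa(\xi)<\infty$, none of these $\eta$ is marked, since $\kappa(U^\infty)>|U|$. So $G'=\lambda/\kappa(\xi)$ on all of $I'_w\setminus J'_\xi$. If $\kappa(\xi)=\infty$, the supremum of $G'$ on this set tends to $0$ as $|w|\to\infty$. Thus $G'$ is continuous, and its integral maps $I'_w$ onto $I_{\sigma w}$.

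Properties (\ref{g1}), (\ref{g2}), (\ref{g4}) and the first part of (\ref{g3}) follow from these choices and Lemma \ref{marker}(\ref{m2}). The integral in (\ref{g3}) is at most
\begin{equation*}
C+\sum_w(d+2)\,r(w)\,(2+2|w|)^K+\sum_{n\geq1}d^n(B/\lambda)^{Ln}(26n\lambda^n)^K.
\end{equation*}
This is at most $C$, by (\ref{ratio}) and $L=2K$.
\end{proof}

\subsection{The map $F$}

Let $\Sigma=(\R/\ell_0\Z)\times\R$, with points $p=(x,u)$. We also use the coordinates $a=x-u$ and $b=x+u$. In these coordinates put
\begin{equation*}
Q_w=I_w\times I_w,\qquad Q'_w=I'_w\times I'_w,\qquad \Delta_\xi=J_\xi\times J_\xi,\qquad \cK=\bigcup_\xi\Delta_\xi.
\end{equation*}
By (\ref{round}), $|u|<1/100$ on each $Q_\alpha$. The \emph{depth} $k(p)$ is the supremum of $|w|$ over the squares $Q_w$ that contain $p$, and it is $0$ if $p\notin Q_\emptyset$. For marked $W$, we write $\Delta_W$ for $\Delta_{W^\infty}$, and $z_W$ for its center. We identify $z_W$ with its $x$-coordinate.

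\begin{prop}\label{propF}
There is a $C^1$ map $F:\Sigma\to\Sigma$ with the following properties.
\begin{enumerate}
\item\label{f1} $F$ is a covering map of degree $d$, with $\det DF>0$ off $\cK$, and $F^{-1}(Q_w)=\bigcup_\alpha Q_{\alpha w}$.
\item\label{f2} If $|u|\geq1/50$, then the second coordinate of $F(x,u)$ has the sign of $u$ and absolute value greater than $5$.
\item\label{f3} Let $W$ be marked of length $n$. Then $F^{n-1}$ is affine on $F(\Delta_W)$, the map $F^n$ acts on $\Delta_W\cong[-1,1]^2$ as $(-g_W)\times(-g_W)$, and $\|DF(z_W)\|\leq2\lambda/n$. There are three periodic points outside $\cK$.
\item\label{f4} For $p\in Q_w$, the norm $\|DF(p)^{-1}\|$ is at most $C\kappa(w)/\lambda$ and $C\kappa(w)\lambda^{|U|-1}$, respectively, in the two cases of Lemma \ref{lemG}(\ref{g2}). For every $p\notin\cK$ it is at most $C\lambda^{5(k(p)+1)/K}$.
\end{enumerate}
\end{prop}

\begin{proof}
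Lift $G$ to $\R$ and put $G_s(x)=\frac12\int_{-1}^1G(x+st)\,dt$. This is $C^1$ in $(x,s)$ and strictly increasing in $x$, with $|\partial_sG_s|\leq2\lambda$. By Jensen's inequality and Lemma \ref{lemG}(\ref{g3}),
\begin{equation}\label{jensen}
G_s'\geq(s/C)^{1/K}.
\end{equation}
Choose smooth functions $0\leq\chi_w\leq1$, supported in the interior of $I'_w$ and equal to $1$ on every $I'_{w\alpha}$, with $|\chi_w'|\leq2/r(w)\leq2\lambda^{|w|}$. On $Q_\emptyset$ put
\begin{equation*}
s(a,b)=\sum_{t\geq1}\lambda^{-5t}\Bigl(1-\sum_{|w|=t}\chi_w(a)\chi_w(b)\Bigr),
\end{equation*}
and extend $s$ to $\Sigma$ by its constant boundary value. Then $s$ is $C^1$, and it vanishes with its gradient on $\cK'=\bigcup J'_\xi\times J'_\xi$. If a point lies in $Q'_w$, with $|w|=k\geq1$, but in no $Q'_{w\alpha}$, then
\begin{equation*}
\lambda^{-5(k+1)}\leq s\leq2\lambda^{-5k},\qquad|\nabla s|\leq C\lambda^{-4k}.
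\end{equation*}

Let $F_1(a,b)=(G_s(a),G_s(b))$ with $s=s(a,b)$. Its derivative is the diagonal matrix with entries $G_s'(a)$ and $G_s'(b)$, up to an error of norm at most $C\lambda|\nabla s|$. By (\ref{jensen}) the error is much smaller than both entries. So $\det DF_1>0$ off $\cK'$, and
\begin{equation}\label{inv}
\|DF_1^{-1}\|\leq2/\min(G_s'(a),G_s'(b)).
\end{equation}
The function $s$ is constant outside $\bigcup Q'_\alpha$ and on each $\partial Q'_w$. By Lemma \ref{lemG}(\ref{g1}), $F_1$ maps $\partial Q'_w$ homeomorphically onto $\partial Q_{\sigma w}$, preserving orientation. Counting preimages by degree, we see that $F_1$ maps $Q'_w\setminus\bigcup Q'_{w\alpha}$ bijectively onto $Q_{\sigma w}\setminus\bigcup Q_{(\sigma w)\alpha}$. On $\cK'$ it is $G\times G$. Hence $F_1$ lifts to a homeomorphism of $\R^2$.

For each flip word $v$, choose a diffeomorphism of $Q_v$ that is the identity near the boundary, and is the rotation by $\pi$ on the concentric square of side $|I_v|-r(v)$. By (\ref{round}) we can bound its derivative and that of its inverse by $C$. Together these give a bi-Lipschitz homeomorphism $\Theta$ of $\Sigma$ with $\Theta(Q_w)=Q'_w$. Let $S(x,u)=(x,\varsigma(u))$, where $\varsigma$ is smooth, odd, convex for $u\geq0$, equal to $u$ for $|u|\leq1/100$, and satisfies $\varsigma(1/50)=10\ell_0$. Define
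\begin{equation*}
F=F_1\circ S\circ\Theta.
\end{equation*}
The map $\Theta$ is smooth except at accumulation points of the flip squares. It fixes these points, and $DF_1=0$ there by Lemma \ref{lemG}(\ref{g3}). So $F$ is $C^1$.

Parts (\ref{f1}) and (\ref{f2}) are now immediate. Part (\ref{f4}) follows from (\ref{jensen}), (\ref{inv}), and Lemma \ref{lemG}(\ref{g1}),(\ref{g2}). On $\cK$ we have $F=(G\circ\vartheta)\times(G\circ\vartheta)$, so the statements about $\Delta_W$ follow from Lemma \ref{lemG}(\ref{g3}),(\ref{g4}) and (\ref{odd}).

A cycle outside $\cK$ avoids $Q_\emptyset$ and has $|u|<1/50$, so it has $|x|<0.52$. It also has $|\varsigma(u)|<1/10$, since otherwise the next point would have $|u|\geq1/40$. Hence $F(x,u)=(x/4,\varsigma(u)/4)$ along the cycle. This leaves $x=0$ and the three solutions of $\varsigma(u)=4u$.
\end{proof}

\begin{rem}
For $\xi$ of least period $n$, the periodic points in $\Delta_\xi$ are its center, of least period $n$, and eight boundary points of least period $2n$. The centers carry the growth of the Lefschetz numbers, and they are the points that we will merge.
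\end{rem}

\subsection{Inverse branches}

\begin{defn}
Let $W$ be marked of length $n$. Its \emph{head} is the shortest prefix $w$ of $\sigma W$, if there is one, such that $|w|\geq2n/5$ and $\sigma^{\lceil n/5\rceil}w$ has no period $\leq n/20$. A \emph{class of period $n$} is a nonempty set consisting of all marked words of length $n$ with a given head.
\end{defn}

There are at most $Cn^2d^{n/4}$ words with no head, and at most as many heads longer than $\lceil2n/5\rceil$. Hence
\begin{equation}\label{count}
\#\{\text{classes of period }n\}+\#\{\text{marked words of length $n$ with no head}\}\leq Cd^{2n/5}.
\end{equation}

Fix a class of period $n\geq n_0$ with head $w$. Choose a lift $\tilde Q_w\subset\R^2$ of $Q_w$, and let $\tilde F$ be the lift of $F$ that fixes the origin. For $W$ in the class, $\tilde F^{n-1}$ sends the lift of $F(z_W)$ in $\tilde Q_w$ to a lift $(x_W,0)$ of $z_W$. Different $W$ give points in different lifts of the squares $Q_\alpha$, so the numbers $x_W$ are at least $1$ apart. Let $x_-$ and $x_+$ be the least and the greatest of them. Let $D\subset\R^2$ be the union of
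\begin{itemize}
\item the rectangle $[x_--\frac13,x_++\frac13]\times[\frac15,\frac35]$,
\item the wedges $\{|x-x_W|\leq\min(u,\frac13),\ u\leq\frac35\}$, and
\item the lifts $\tilde\Delta_W$ of $\Delta_W$ centered at $(x_W,0)$.
\end{itemize}
The wedges lie in lifts of $Q_\emptyset$. At a point of the wedge of $W$ we have $a\leq x_W\leq b$, so every lifted square containing this point contains $(x_W,0)$. In particular, $D$ meets the lift of $\cK$ only in the squares $\tilde\Delta_W$. Let $\Phi:D\to\Sigma$ be $\tilde F^{-(n-1)}$ followed by the projection to $\Sigma$. Thus $\Phi(x_W,0)=F(z_W)$.

\begin{lem}\label{branch}
We have $\Phi(D)\subset Q_w$. The map $\Phi$ is $C^1$ with $\|D\Phi\|\leq(4d^3)^{-n}$, and $\Phi(D)$ has diameter at most $C(4d^2)^{-n}$.
\end{lem}

\begin{proof}
Let $X_{i,j}$ be the square over the convex hull of $I_\emptyset+i\ell_0$ and $I_\emptyset+j\ell_0$. The lifts of the $Q_\alpha$ in $X_{i,j}$ are mapped into $X_{di,dj+d-1}$. Conversely, $\tilde F^{-1}(X_{di,dj+d-1})\subset X_{i,j}$. Indeed, $G_s$ is increasing and agrees with $G$ at the endpoints of the $I_\alpha$, the map $S^{-1}$ shrinks the interval between $a$ and $b$, and $\Theta$ preserves $X_{i,j}$. Write $\tilde F^{|w|}(\tilde Q_w)=X_{i,i}$ and $t=n-1-|w|$. The points $(x_W,0)$ lie in $X_{d^ti,\,d^t(i+1)-1}$. So does $D$, because the outer gaps of $I_\emptyset$ have length $1$. This proves $\Phi(D)\subset Q_w$. It also shows that any two points of $D$ are joined in $D$ by a path of length at most $Cd^n$. It remains to bound the derivative.

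Take $p\in D$. Let $v$ be the longest word of length at most $14n$ with $\Phi(p)\in Q_v$, and put $N=\min(|v|,n-1)$. We multiply the bounds of Proposition \ref{propF}(\ref{f4}) at the points $F^i\Phi(p)$ for $0\leq i<n-1$. Each $i\geq N$ contributes at most $C\lambda^{5/K}$. For $i<N$ the point lies in $Q_{\sigma^iv}$, and there are three cases.

\setcounter{case}{0}
\begin{case} $\sigma^iv$ is not a prefix of a marked sequence.

The contribution is at most $C\kappa(\sigma^iv)/\lambda$. If $|v|=14n$, then $p$ is not in the rectangle, so $v$ is a prefix of $\sigma W^\infty$ for some $W$ in the class. Every $i<N$ then falls under this case, by Lemma \ref{marker}(\ref{m2}). So in the other two cases $F^i\Phi(p)$ has depth exactly $|\sigma^iv|$.
\end{case}

\begin{case} $\sigma^iv$ is a prefix of a marked $U^\infty$, and $|\sigma^iv|>E|U|$.

The contribution is at most $C\kappa(\sigma^iv)\lambda^{|U|-1}$, and we must bound the sum of the $|U|$. Indices with the same $U$ are congruent modulo $|U|$. By Fine--Wilf, a later index with a different marked word has a suffix shorter than $2|U|$. By induction on $k$, the suffixes of length at most $k$ therefore contribute at most $k+4k/E\leq2k$ to the sum. Now let $i$ be the first index in this case. Since $|U|\leq14n/E\leq n/20$, the definition of the head gives $i>n/5$. The sum is at most
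\begin{equation*}
(N-i+|U|)+4|U|\leq N-n/5+70n/E.
\end{equation*}
The last bound also holds if there is no such index.
\end{case}

\begin{case} Otherwise.

Now $\sigma^iv$ is a prefix of a marked $U^\infty$ and has length $k\leq E|U|$. The contribution is at most $C\lambda^{10k/K}$. By Lemma \ref{marker}(\ref{m1}), two such lengths $k'<k$ satisfy $k'<2E(k-k')$. So there are at most $C\log n$ of them, and their sum is at most $14n(2E+1)$.
\end{case}

By (\ref{ratio}), $\prod_{i<N}\kappa(\sigma^iv)\leq\lambda^{|v|}r(v)\leq B^{14n}$. So the whole product is at most $C^n$ times $\lambda$ to the power
\begin{equation*}
-\frac n5+\frac{70n}E+\frac{140(2E+1)n+5n}K+C\log n\leq-\frac n6.
\end{equation*}
For large $\lambda$ this is at most $(4d^3)^{-n}$.
\end{proof}

\section{The map of the three-sphere}\label{sphere}

We work first in $\Sigma\times\R$, with points $q=(p,y)$, projection $\pr(q)=p$, and norm $\max(|p|,|y|)$. From now on, positive constants $c$ and $C$ may depend on the parameters already chosen, but never on $\Lambda$. Put
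\begin{equation*}
\rho_n=\lambda^{-4Ln},\qquad\omega_n=(3d^2)^{-n}.
\end{equation*}
The symbol $o(\cdot)$ refers to $n\to\infty$, uniformly over the classes. For $|W|=n$ we have $|J_{W^\infty}|\geq2^{-n}\lambda^{-Ln}$. Hence $\sqrt{\rho_n}=o(|J_{W^\infty}|)$, and also $\sqrt{\rho_n}=o(\omega_n)$.

\subsection{Trees}

For each class $\fc$ choose a member $W$, and let $e_\fc\in I_\emptyset$ be the $x$-coordinate of $F(z_W)$.

\begin{lem}\label{lanes}
There are a $C^1$ function $\gamma:\R\to I_\emptyset$ and disjoint intervals $\Gamma_\fc\subset[\frac14,\frac12]$ such that $\gamma=e_\fc$ on $\Gamma_\fc$, and $|\Gamma_\fc|=c(2d)^{-n}$ if $\fc$ has period $n$.
\end{lem}

\begin{proof}
The points $e_\fc$ are distinct. No gap contains one and each $J_\xi$ contains at most one, so their closure is a null set. Hence there is a continuous $\eta\geq0$ on $I_\emptyset$ that vanishes on this closure and at the endpoints, with $1/\eta$ integrable. Give $I_\emptyset$ the finite measure $dx/\eta$, plus an atom of mass $(2d)^{-n}$ at each $e_\fc$. The monotone inverse $\gamma$ of its distribution function is constant on the jump intervals, and it is a primitive of the continuous function $\eta\circ\gamma$. Rescale its domain to $[\frac14,\frac12]$ and extend it by constants.
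\end{proof}

\begin{defn}
Let $\fc$ be a class of period $n\geq n_0$. Let $\theta$ be the increasing affine function that maps $[x_-,x_++\frac14]$ onto the middle third of $\Gamma_\fc$. The \emph{tree} $T$ of $\fc$ is the image in $\Sigma\times\R$ of the union $\tilde T\subset\R^3$ of
\begin{itemize}
\item the \emph{legs} $\{(x_W,0,y):0\leq y\leq1\}$, for $W\in\fc$,
\item the \emph{rays} $\{(x_W,t\theta(x_W),1+t):0\leq t\leq1\}$, for $W\in\fc$, and
\item the \emph{spiral} $\{(x,\theta(x),2):x_-\leq x\leq x_++\frac14\}$.
\end{itemize}
We call $n=n(T)$ the \emph{period} of $T$, and the words $W\in\fc$ its \emph{leaves}. The end of the spiral with $x=x_++\frac14$ is the \emph{root} of $T$.
\end{defn}

Put $R(q)=\rho_n+\omega_n\max(y-1,0)$. For $0<t\leq2$, let $\Omega_T(t)\subset\R^3$ be the union of the open balls of radius $tR(q)$ about the points $q\in\tilde T$. Then $\pr\Omega_T(2)\subset D$.

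\begin{lem}\label{disjoint}
The sets $\Omega_T(2)$ project injectively to $\Sigma\times\R$, and their images are pairwise disjoint.
\end{lem}

\begin{proof}
Call one of the balls \emph{upper} if its center has height at least $1+\sqrt{\rho_n}$. In an upper ball, $u/(y-1)=\theta(x)+O(\omega_n)$. The slope of $\theta$ is at least $c(2d^2)^{-n}$, which is much larger than $\omega_n$. So if two points of upper balls have the same image, then they belong to the same class and are equal.

In any other ball, $|p-(x_W,0)|\leq2\sqrt{\rho_n}$ for a leaf $W$, and $y\leq1+2\sqrt{\rho_n}$. A second point with the same image lies in a ball about the leg or ray of some leaf $U$, of radius $O(\sqrt{\rho_n}+\rho_{|U|})$. Thus $|z_W-z_U|=O(\sqrt{\rho_n}+\rho_{|U|})$. The intervals $J_{W^\infty}$ and $J_{U^\infty}$ then meet. So $U=W$, and the two points are equal.
\end{proof}

We identify $\Omega_T(t)$ with its image, and so regard $\Phi$ as a function $\Phi_T$ on it. Let $Z_T$ be the open $\rho_n$-neighborhood of $T$, let $Z_T^0$ be the open $\rho_n/2$-neighborhood, and put $Z=\bigcup_TZ_T$. Let $\cS$ be the set where $\frac54\leq y\leq\frac32$ and $x$ is not in the interior of any $I_\alpha$. It is at positive distance from $\bigcup_T\Omega_T(2)$.

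\begin{prop}\label{propP}
There is a $C^1$ map $P:(\Sigma\times\R)\setminus\cS\to\Sigma$ with the following properties.
\begin{enumerate}
\item\label{p1} $P(p,y)=F(p)$ if $y\leq\frac12$ and $(p,y)\notin Z$.
\item\label{p2} $P(Z)\subset Q_\emptyset$, and $P=\Phi_T$ on $Z_T^0$.
\item\label{p3} Let $q=(p,y)\in Z_T$ and $n=n(T)$, and put $p'=F^{n-1}P(q)$. Either $P(q)=\Phi_T(q)$, so that $p'=p$, or there is a leaf $W$ with $P(q)\in F(\Delta_W)$ and $|p'-z_W|\leq|p-z_W|\leq\sqrt{\rho_n}/4$.
\end{enumerate}
\end{prop}

\begin{proof}
Take smooth functions $\beta_1,\beta_2:\R\to[0,1]$, where $\beta_1$ drops from $1$ to $0$ inside $(\frac12,\frac34)$ and $\beta_2$ does so inside $(\frac54,\frac32)$. Put
\begin{equation*}
P_0(x,u,y)=\begin{cases}F(x,\beta_1(y)u)&y\leq\frac54,\\
\beta_2(y)F(x,0)+(1-\beta_2(y))\bigl(\gamma(\frac u{y-1}),0\bigr)&y\geq\frac54.\end{cases}
\end{equation*}
Convex combinations are taken in $Q_\emptyset$, which is possible off $\cS$. Choose smooth $0\leq\varphi_T\leq1$, supported in $\Omega_T(1)$ and equal to $1$ on $\Omega_T(\frac12)$, with $|\nabla\varphi_T|\leq C/R$. Both $P_0$ and $\Phi_T$ map $\Omega_T(1)$ into $Q_\emptyset$, and we define
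\begin{equation*}
P=P_0+\sum_T\varphi_T\,(\Phi_T-P_0).
\end{equation*}
The terms have disjoint supports. So $P$ is $C^1$ once we show that, on $\Omega_T(1)$, the derivatives of $P_0$ and $\Phi_T$ are $o(1)$ and $|\Phi_T-P_0|=o(R)$.

For $y\leq\frac32$, the point $(x,\beta_1(y)u)$ is within $CR$ of $z_W$ for a leaf $W$. Near $z_W$ we have $DF=o(1)$, by Proposition \ref{propF}(\ref{f3}) and uniform continuity. So $F(x,\beta_1(y)u)$ has derivative $o(1)$ and differs from $F(z_W)$ by $o(R)$. The same holds for $\Phi_T$ by Lemma \ref{branch}, because $|p-z_W|\leq CR/\omega_n$. For $y\geq\frac54$ we have $R\geq\omega_n/4$, and $\gamma(u/(y-1))$ is the constant $e_\fc$. The points $(e_\fc,0)$, $F(z_W)$, and $\Phi_T(q)$ all lie in $\Phi(D)$, which has diameter $o(\omega_n)$. This proves the estimates.

Parts (\ref{p1}) and (\ref{p2}) are clear. If $q\in Z_T$ and $\varphi=\varphi_T(q)\neq1$, then $q$ is within $\rho_n$ of a point of $T$ where $R<2\rho_n$. So $y\leq\frac54$ and $|p-z_W|\leq2\rho_n/\omega_n\leq\sqrt{\rho_n}/4$ for a leaf $W$. Proposition \ref{propF}(\ref{f3}) gives $P(q)\in F(\Delta_W)$ and
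\begin{equation*}
p'-z_W=\varphi\cdot(x-z_W,\,u)-\tfrac12(1-\varphi)\,(x-z_W,\,\beta_1(y)u).
\end{equation*}
This proves (\ref{p3}).
\end{proof}

\subsection{The third coordinate}

Define the $1$-Lipschitz function
\begin{equation*}
\delta(q)=\min\Bigl(1,\ \inf_T\bigl(\dist(q,T)+\rho_{n(T)}\bigr)\Bigr).
\end{equation*}
By Lemma \ref{disjoint}, $\rho_n\leq\delta\leq2\rho_n$ on $Z_T$. The next lemma fixes $A$. It says that an orbit which comes very close to the trees of long period must then stay away from all trees for a while.

\begin{lem}\label{recur}
For large $A$ we have $\delta\geq2e^{-A}$ on $\cS$, and the following holds. Suppose $j\geq1$ and $\delta(q)\leq e^{-Aj}$, and put $p_j=F^{j-1}P(q)$. Then $\delta(p_j,y)\geq e^{-Aj/2}$ for all $y$, and
\begin{equation*}
\dist(p_j,\pr T')\geq\tfrac12\sqrt{\rho_{n(T')}}\quad\text{for every tree }T'.
\end{equation*}
In particular, $p_j\notin\pr Z$.
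\end{lem}

\begin{proof}
In this proof the constants do not depend on $A$. Choose a tree $T$ of period $n$ with $\dist(q,T)+\rho_n\leq2e^{-Aj}$, and a leaf $W$ of $T$. Then $n\geq cAj\geq2j$. By Lemma \ref{branch}, $|P(q)-F(z_W)|\leq Ce^{-Aj}+\omega_n$. Hence
\begin{equation*}
|p_j-F^j(z_W)|\leq C^je^{-cAj}\leq\tfrac12\sqrt{\rho_{2j}}.
\end{equation*}
Let $T'$ have period $n'$. Each point of $\pr T'$ has $u\geq\frac14$, or has $x=z_U$ for a leaf $U$. The point $F^j(z_W)$ has $u=0$ and $x\in J_{\sigma^jW^\infty}$. If $n'<2j$, then $\sigma^jW^\infty\neq U^\infty$, so $|F^j(z_W)-z_U|\geq\frac12|J_{U^\infty}|\geq\sqrt{\rho_{n'}}$. If $n'\geq2j$, the two sequences differ within $12j$ letters by Lemma \ref{marker}(\ref{m1}). The two points are then separated by a gap of length at least $\lambda^{-12j}\geq\sqrt{\rho_{2j}}$. In both cases
\begin{equation*}
\dist(p_j,\pr T')\geq\tfrac12\max\bigl(\sqrt{\rho_{n'}},\sqrt{\rho_{2j}}\bigr)\geq e^{-Aj/2}.\qedhere
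\end{equation*}
\end{proof}

The usual construction of a regularized distance \cite[Chapter VI, \S2]{Stein} gives a function $\delta_1$ with $c\delta\leq\delta_1\leq\delta/10$ that is smooth on $\{\delta>0\}$, with $|\nabla\delta_1|\leq\frac12$ there. Put
\begin{equation*}
\mu(p)=1/\log(1/\delta_1(p,0)),
\end{equation*}
with $\mu(p)=0$ if $\delta(p,0)=0$.

\begin{defn}
A point $q=(p,y)$ is \emph{low} if $|y|\leq\delta_1(q)$, and \emph{high} otherwise.
\end{defn}

Low points have $|y|\leq1/10$. If $|p-z_W|<\rho_{|W|}$ for a leaf $W$ and $y\leq-\rho_{|W|}$, then $\delta\leq2|y|$, so the point is high. Therefore
\begin{equation}\label{lowZ}
\text{a low point lies in $Z$ if and only if $|p-z_W|<\rho_{|W|}$ for some leaf $W$.}
\end{equation}

\begin{lem}\label{product}
Let $p_1,\ldots,p_N$ be consecutive points of an orbit of $F$, with $(p_i,0)\notin Z$ and $\delta(p_i,0)\geq e^{-AN}$ for all $i$. Then $\prod_i\mu(p_i)\geq C^{-N}$.
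\end{lem}

\begin{proof}
Let $k_i$ be the largest integer $k$ with $\delta(p_i,0)\leq e^{-Ak}$. Then $0\leq k_i\leq N$ and $1/\mu(p_i)\leq C(1+k_i)$. For $1\leq k\leq N$, Lemma \ref{recur} shows that the indices with $k_i\geq k$ are more than $k$ apart, so there are at most $2N/k$ of them. Hence
\begin{equation*}
\sum_i\log(1+k_i)\leq\sum_{k\geq1}\frac{2N}k\log\Bigl(1+\frac1k\Bigr)\leq4N.\qedhere
\end{equation*}
\end{proof}

\begin{lem}\label{tower}
Let $q=(p,y)\in Z_T$ and $n=n(T)$, and put $p_j=F^{j-1}P(q)$. For $1\leq j<n$, the point $p_j$ lies in no $\Delta_U$ with $U$ marked, and
\begin{equation*}
\delta(p_j,0)\geq e^{-A(n-j)},\qquad\prod_{i=j}^{n-1}\mu(p_i)\geq C^{-(n-j)}.
\end{equation*}
\end{lem}

\begin{proof}
Suppose $p_j\in\cK$. Then $p_n\in\cK$. By Proposition \ref{propP}(\ref{p3}) and the description of $D$, we have $p\in\Delta_W$ and $p_1\in F(\Delta_W)$ for a leaf $W$. So $p_j\in\Delta_{\sigma^jW^\infty}$, and $\sigma^jW^\infty$ is not marked. This proves the first claim, and hence $(p_j,0)\notin Z$. Since $p_n$ is within $\sqrt{\rho_n}/4$ of $\pr T$, Lemma \ref{recur} applied to $(p_j,0)$ gives the bound on $\delta$. Lemma \ref{product} gives the bound on the product.
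\end{proof}

Let $0\leq\beta\leq1$ be smooth, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. Put $Y_0=0$ where $\delta=0$, and elsewhere
\begin{equation*}
Y_0=\Lambda\Bigl(\beta(y/\delta_1)\,\mu(p)\,y+\bigl(1-\beta(y/\delta_1)\bigr)\sgn(y)\,\delta_1^2\Bigr).
\end{equation*}
Where $\beta(y/\delta_1)\neq0$, the numbers $\delta(p,0)$ and $\delta(q)$ are comparable. Hence
\begin{equation}\label{Ysmall}
|Y_0|/\delta+|\nabla Y_0|\leq C\Lambda/\log(1/\delta_1),
\end{equation}
and so $Y_0$ is $C^1$. It has the sign of $y$ where $\delta>0$, and
\begin{equation}\label{Ybig}
Y_0=\Lambda\mu(p)y\text{ at low points},\qquad|Y_0|\geq c\Lambda\delta^2\text{ at high points}.
\end{equation}

On $Z_T$, in the notation of Lemma \ref{tower}, put $M_T(q)=\prod_{j=1}^{n-1}\Lambda\mu(p_j)$. That lemma gives $M_T\geq(\Lambda/C)^{n-1}$ and $|\nabla\log M_T|\leq C^n$. So for large $\Lambda$, both $1/M_T$ and $y/M_T$ have $C^1$ norm at most $\rho_n^3$. Choose smooth $0\leq\eta_T\leq1$, supported in $Z_T$ and equal to $1$ on $Z_T^0$, with $|\nabla\eta_T|\leq C/\rho_n$. Define
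\begin{equation*}
Y=Y_0+\sum_T\eta_T\,(y/M_T-Y_0).
\end{equation*}
By (\ref{Ysmall}) the $C^1$ norms of the terms tend to $0$, so $Y$ is $C^1$. It still has the sign of $y$ where $\delta>0$. On $Z_T$ we have $|Y_0|\geq c\Lambda\rho_n^2|y|$ by (\ref{Ybig}), and therefore
\begin{equation}\label{drift}
|Y|\geq|y|/M_T\quad\text{on }Z_T.
\end{equation}

Write $S^3$ as the set of nonzero triples $[\zeta:u:y]\in\mathbb{C}\times\R^2$ modulo positive scalars. Embed $\Sigma\times\R$ by $\zeta=\exp(2\pi ix/\ell_0)$, and let $\B\subset\Sigma\times\R$ be the solid torus $u^2+y^2\leq9$.

\begin{prop}\label{propf1}
There is a $C^1$ map $f_1:S^3\to S^3$ of degree $d$ with the following properties.
\begin{enumerate}
\item\label{s1} The complement of $\B$ is mapped into itself and contains no periodic point.
\item\label{s2} $f_1=(P,Y)$ on $Z$, at the low points of $\B$, and where $\delta\leq e^{-A}$. All other points of $\B$ are mapped out of $\B$.
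\item\label{s3} Every point of $Z_T^0$ first returns to $Z$ at time $n(T)$, and it returns to itself.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a smooth $0\leq\chi\leq1$ that vanishes near $\cS$, such that $\chi\neq1$ only at points outside $Z$ with $y>1$ and $\delta>e^{-A}$. Write $P=(P^x,P^u)$, and on $\B$ put
\begin{equation*}
f_1=[\chi\exp(2\pi iP^x/\ell_0):\chi P^u:Y].
\end{equation*}
For large $\Lambda$, (\ref{Ybig}) gives $|Y|>5$ at high points outside $Z$ with $\delta>e^{-A}$. So $f_1$ is well defined and (\ref{s2}) holds.

Consider the same formula for $3\leq|(u,y)|\leq5$. There the vector $(\chi P^u,Y)$ has length greater than $5$: use $Y$ if $|y|\geq\frac12$, and Proposition \ref{propF}(\ref{f2}) otherwise. It is never a negative multiple of $(u,y)$. As $|(u,y)|$ goes from $3$ to $4$, cut off the first coordinate to $0$. As it goes from $4$ to $5$, deform the vector linearly to $(u,y)$ and then rotate it by an irrational multiple of $\pi$. On the rest of $S^3$, send $[\zeta:u:y]$ to $[0:u:y]$ and apply the same rotation. Every point outside $\B$ stays outside $\B$ and reaches the circle $\zeta=0$ within two steps. This proves (\ref{s1}).

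To find the degree, take $p\notin Q_\emptyset$ with $|u|<1$. A preimage of $(p,0)$ lies in $\B$ and has $Y=0$, so it has $y=0$ or $\delta=0$. But $P$ maps $Z$ into $Q_\emptyset$, and by continuity it maps $\{\delta=0\}$ into $Q_\emptyset$. So the preimages are the $d$ points of $F^{-1}(p)\times\{0\}$. At each of them the Jacobian is $\Lambda\mu\det DF>0$.

Let $q=(p,y)\in Z_T^0$, and put $y_j=y/\prod_{i=j}^{n-1}\Lambda\mu(p_i)$. For $1\leq j<n$ and large $\Lambda$, Lemma \ref{tower} gives
\begin{equation*}
|y_j|\leq3(C/\Lambda)^{n-j}\leq\tfrac12\delta_1(p_j,0).
\end{equation*}
So $(p_j,y_j)$ is low, and it is outside $Z$ by (\ref{lowZ}). It lies in $\B$ by Proposition \ref{propF}(\ref{f2}), since $p_n=p$. By induction $f_1^j(q)=(p_j,y_j)$, and $f_1^n(q)=q$.
\end{proof}

\subsection{Periodic orbits}

\begin{lem}\label{escape}
Let $f:S^3\to S^3$ agree with $f_1$ outside $Z$. Then every periodic point of $f$ outside $Z$ is a low point of $\B$. A cycle of $f$ that misses $Z$ is a cycle of $F$ in $\Sigma\times\{0\}$.
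\end{lem}

\begin{proof}
Every cycle lies in $\B$. Suppose a cycle contains high points outside $Z$, and let $q$ be one of them with $\delta(q)$ maximal. If $\delta(q)=0$, then $f(q)=(P(q),0)$. By Lemma \ref{recur} the orbit then stays in $(\Sigma\times\{0\})\setminus Z$ and never returns to $q$. So there is a largest integer $j$ with $\delta(q)\leq e^{-Aj}$, and $j\geq1$ by Proposition \ref{propf1}(\ref{s2}).

We claim that for $1\leq i\leq j$ the point $f^i(q)$ lies over $p_i=F^{i-1}P(q)$, is outside $Z$, and is low. Indeed, if it lies over $p_i$, then Lemma \ref{recur} shows that it is outside $Z$ and has $\delta\geq e^{-Aj/2}>\delta(q)$. So it is low by the choice of $q$, and its image lies over $p_{i+1}$. By (\ref{Ybig}) and Lemma \ref{product}, the last coordinate of $f^{j+1}(q)$ has absolute value at least
\begin{equation*}
c\Lambda e^{-2A(j+1)}(\Lambda/C)^j>3.
\end{equation*}
This is a contradiction.

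A cycle of length $N$ that misses $Z$ therefore consists of low points. It lies over a cycle $p_1,\ldots,p_N$ of $F$, and $(p_i,0)\notin Z$ by (\ref{lowZ}). Lemma \ref{recur} with $j=N$ gives $\delta(p_i,0)>e^{-AN}$. By Lemma \ref{product}, one circuit multiplies $y$ by at least $(\Lambda/C)^N>1$. Hence $y=0$.
\end{proof}

To treat the cycles that meet $Z$, we need a quantity that is monotone along them. Recall that $\pr Z$ meets $\cK$ only in the squares $\Delta_W$ of the leaves. For $q=(p,y)\in Z$, put $\nu(p)=|p-z_W|$ if $p\in\Delta_W$, and $\nu(p)=|u|$ if $p\notin\cK$. Define
\begin{equation*}
H(q)=\bigl(k(p),\,-\nu(p),\,|y|\bigr),
\end{equation*}
and order these triples lexicographically.

\begin{lem}\label{monotone}
Let $q=(p,y)\in Z$. Suppose that the orbit of $q$ under $f_1$ first returns to $Z$ at $q'=(p',y')$, and that the points in between are low points of $\B$. Then $H(q')\geq H(q)$. If $p\in\Delta_W$, then also $p'\in\Delta_W$, $|y'|\geq|y|$, and $y'$ has the sign of $y$.
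\end{lem}

\begin{proof}
Let $q\in Z_T$ and $n=n(T)$. Up to the return, $f_1^j(q)$ lies over $p_j=F^{j-1}P(q)$.

\setcounter{case}{0}
\begin{case} The return occurs at a time $j<n$.

Since $p_j\in\pr Z$, Lemma \ref{tower} gives $p_j\notin\cK$. So $p_n\notin\cK$, and $p_n=p$ by Proposition \ref{propP}(\ref{p3}). If $p\in Q_\emptyset$, then $k(p_j)=k(p)+n-j>k(p)$. Otherwise $p$ comes from the rectangle in $D$, so $k(p)=0$ and $\nu(p)\geq\frac15$. Here $\nu(p_j)<1/50$ by Proposition \ref{propF}(\ref{f2}). Either way $H(q')>H(q)$.
\end{case}

\begin{case} There is no return before time $n$.

By (\ref{drift}), $f_1^n(q)=(p_n,y_n)$, where $y_n$ has the sign of $y$ and $|y_n|\geq|y|$. Suppose this point is outside $Z$. Then it is low, so $|y|\leq1/10$. Hence $|p_n-z_W|\leq|p-z_W|<\rho_n$ for a leaf $W$, contrary to (\ref{lowZ}). So $q'=(p_n,y_n)$, and the claims follow from Proposition \ref{propP}(\ref{p3}).\qedhere
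\end{case}
\end{proof}

We now replace each tree by its root.

\begin{lem}\label{collapse}
There is a $C^1$ map $h:S^3\to S^3$, homotopic to the identity, that is the identity outside $Z$, maps each $Z_T$ bijectively to itself, and fixes the roots. There is also a function $H^*$, defined on $Z$ minus the roots, with the following properties.
\begin{enumerate}
\item\label{c1} $H^*(h(q))>H^*(q)$.
\item\label{c2} If $q$ and $q'$ are as in Lemma \ref{monotone} and neither is a root, then $H^*(q')\geq H^*(q)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a tree $T$ with root $o$, and write $\rho=\rho_{n(T)}$. The \emph{column} of a leaf $W$ is the set $|p-z_W|<\rho/100$. Its \emph{stem} is the part with $-\rho/2<y<1+\rho/2$, which lies in $Z_T^0$. Call a curve in $Z_T^0$ \emph{admissible} for $W$ if
\begin{itemize}
\item outside the column it has $\dot u<0$, and also $|\dot x|<|\dot u|$ and $|x-z_W|<u$ wherever $u\leq1/10$, and
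\item from the time it enters the column, it stays in the stem.
\end{itemize}
Until such a curve enters the column, the pair $(k,-\nu)$ increases strictly along it. Indeed, $k=0$ for $u\geq1/10$, and for $u\leq1/10$ the interval $[a,b]$ shrinks, so $k$ does not decrease. Also $u$ decreases throughout, and $|p-z_W|$ decreases in $\Delta_W$.

Join $o$ to the point $(z_W,0)\in\Sigma\times\{0\}$ by a smooth arc. The arc follows the spiral inward, then follows the ray of $W$ until $|p-z_W|=\rho/200$, and then descends in the stem. All curves $C^1$-close to it are admissible. Since we are in dimension three, we can perturb these arcs so that they meet only at $o$ and leave $o$ along distinct straight segments.

The arcs, with $o$ removed, then have disjoint tubular neighborhoods in $Z_T^0\setminus\{o\}$ that are thin cones near $o$. Give each one coordinates $(t,v)$, with $t<1$ and $v$ in the open unit disk. We arrange that the arc is $\{t\leq0,\ v=0\}$, that points tend to $o$ as $t\to-\infty$, and that every line $v=\text{const}$ is admissible. Choose a smooth $0\leq\varepsilon(t,v)\leq1$ that vanishes exactly on the arc and equals $1$ if $|v|\geq\frac12$ or $t\geq\frac12$. Let $\psi_v$ solve
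\begin{equation*}
\psi_v'=\varepsilon(\psi_v,v),\qquad\psi_v(\tfrac12)=\tfrac12.
\end{equation*}
Then $\psi_v(t)\geq t$. The image of $\psi_v$ is $(-\infty,1)$ for $v\neq0$, and it is $(0,1)$ for $v=0$. The maps $(t,v)\mapsto(\psi_v(t),v)$, extended by the identity, give a diffeomorphism $\psi$ from $Z_T\setminus\{o\}$ onto the complement of the arcs in $Z_T$. We do this for every tree and put $H^*=H\circ\psi$.

Let $V$ be the vector field $(-\beta(10y)(p-z_W),\,y)$ on $Z_T$, where $W$ is the leaf with the nearest leg. It vanishes only at the points $(z_W,0)$, and $H$ increases strictly along its other trajectories. These zeros lie on the arcs, so $\psi^*V$ has no zero. Multiply $\psi^*V$ by a positive smooth function that decays so quickly at $o$ and at $\partial Z_T$ that the product extends by zero to a smooth field. Take this function so small that the time-one map is within $1/n(T)$ of the identity in $C^1$. Let $h$ be this map on each $Z_T$, and the identity elsewhere. Then $h$ is $C^1$ and homotopic to the identity, and (\ref{c1}) holds.

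For (\ref{c2}), if $q$ lies in some $Z_T^0$, then $q'=q$ by Proposition \ref{propf1}(\ref{s3}). Otherwise $H^*(q)=H(q)\leq H(q')$, and we may assume $\psi(q')\neq q'$. Then $\psi$ moves $q'$ forward along an admissible curve for some leaf $W$. If $q'$ is outside the column of $W$, this increases $H$, and we are done. If $q'$ is in the column, then $q'$ and $\psi(q')$ are in the stem. In that case $q$ is not in the column. If it were, it would be above or below the stem, and so would $q'$ by Lemma \ref{monotone}. By the same lemma, either $k(p)<\infty$, or $p\in\Delta_W$ and $\nu(p)\geq\rho_{|W|}/100$. In both cases $H(q)<H(\psi(q'))$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{main}
For every integer $d\geq2$ there are a $C^1$ map $f:S^3\to S^3$ of degree $d$ and a constant $C$ such that
\begin{equation*}
\#\Fix(f^N)\leq Cd^{N/2}\quad\text{for all }N\geq1.
\end{equation*}
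In particular, $f$ does not satisfy the growth rate inequality.
\end{thm}

\begin{proof}
Let $f=f_1\circ h$. It is $C^1$, has degree $d$, and agrees with $f_1$ outside $Z$. Consider a cycle of $f$.

\setcounter{case}{0}
\begin{case} The cycle meets $Z$.

By Lemma \ref{escape}, its points outside $Z$ are low points of $\B$. If it contained no root, then by Lemma \ref{collapse} the function $H^*$ would increase strictly from each visit to $Z$ to the next, which is impossible. So it is the orbit of the root of a tree $T$. By Proposition \ref{propf1}(\ref{s3}) it has least period $n(T)$.
\end{case}

\begin{case} The cycle misses $Z$.

By Lemma \ref{escape} it is a cycle of $F$, and it does not contain $z_W$ for any leaf $W$. By Proposition \ref{propF}(\ref{f3}) there are three possibilities. It is one of the three fixed points outside $\cK$. Or it is the orbit of $z_W$, where $W$ has no head or $|W|<n_0$. Or it consists of boundary points of squares $\Delta_\xi$. There are eight of these points, of least period $2n$, for each sequence $\xi$ of least period $n$.
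\end{case}

The boundary points contribute $8d^{N/2}$ to $\#\Fix(f^N)$ if $N$ is even, and nothing if $N$ is odd. By (\ref{count}),
\begin{equation*}
\#\Fix(f^N)\leq C+8d^{N/2}+\sum_{n\mid N}Cn\,d^{2n/5}\leq Cd^{N/2}.\qedhere
\end{equation*}
\end{proof}

\section{Consequences}\label{consequences}

\subsection{Spheres of higher dimension}

\begin{cor}\label{higher}
For all $m\geq3$ and $d\geq2$ there is a $C^1$ map $f:S^m\to S^m$ of degree $d$ with $\#\Fix(f^n)=O(d^{n/2})$.
\end{cor}

\begin{proof}
We induct on $m$, starting from Theorem \ref{main}. Let $g:[0,\pi]\to[0,\pi]$ be smooth and nondecreasing, constant near each endpoint, with fixed points exactly $0$, $\pi/2$, and $\pi$. Given $f$ on $S^m$, define a map of $S^{m+1}$ by
\begin{equation*}
(q\sin t,\,\cos t)\mapsto(f(q)\sin g(t),\,\cos g(t)).
\end{equation*}
It is constant near each pole, so it is $C^1$, and it has degree $d$. Its periodic points are the two poles and the periodic points of $f$ on the equator.
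\end{proof}

\begin{cor}\label{sharp}
Let $m\geq1$. Every $C^1$ map of $S^m$ satisfies the growth rate inequality if and only if $m\leq2$.
\end{cor}

\begin{proof}
On the circle, the intermediate value theorem gives $\#\Fix(f^n)\geq|1-d^n|$. The case $m=2$ is Myszkowski's theorem \cite[Theorem A]{My}. For $m\geq3$ apply Corollary \ref{higher}.
\end{proof}

\subsection{Fixed point indices}

The Shub--Sullivan bound on the indices of a periodic point depends on the point. For a single map it can grow exponentially with the period.

\begin{cor}
Let $f$ be the map of Theorem \ref{main}. There is $c>0$ such that, for every $n\geq1$, some fixed point of $f^n$ has index at most $-c\,d^{n/2}$.
\end{cor}

\begin{proof}
By the Lefschetz--Hopf theorem the indices add up to $1-d^n$, and there are at most $Cd^{n/2}$ of them.
\end{proof}

\end{document}
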